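\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Time--space profiles of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finitely presented group $G$, let $P_G(n,s)$ be the time needed to reduce the trivial words of length at most $n$ to the empty word when no word longer than $s$ may occur. We prove a Higman embedding theorem that controls both resources in the same derivation. If the word problem of a finitely generated group $H$ is solved deterministically in time $T$ and space $S$, where $T$ is easy to compute, then $H$ is an undistorted subgroup of a finitely presented group having derivations of time $T^{O(1)}$ and space $O(S)$. For nondeterministic machines the space is $O(S\log T)$. We also determine, up to equivalence, all the functions $P_G$. In particular, there are groups with polynomial Dehn function and linear filling length in which null-homotopies of linear length require exponential area.
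\end{abstract}

\section{Introduction}

An algorithm spends time and memory in the same run, and saving one of them may be costly in the other. For the word problem, each resource separately is known to correspond to a filling invariant of finitely presented overgroups. Here we consider the two together.

Let $G$ be given by a finite presentation. A {\it derivation} is a sequence of words $w_0\to\dots\to w_t$ in which every step inserts or deletes a subword $aa^{-1}$, a relator, or the inverse of a relator. Its {\it time} is $t$ and its {\it space} is $\max|w_i|$. Let $P_G(n,s)$ be the least $t$ such that every word of length $\le n$ that is trivial in $G$ has a derivation to the empty word of time $\le t$ and space $\le s$. We put $P_G(n,s)=\infty$ if there is no such $t$, and call $P_G$ the {\it profile} of $G$.

The Dehn function is $\min_sP_G(n,s)$. Gromov's filling length $FL_G(n)$ (see \cite{Gr,GR}) is the least $s$ for which $P_G(n,s)$ is finite. A derivation of space $s$ that uses relators $a$ times can be shortened to time $O((a+1)s)$, so the reader may replace ``time'' by ``area'' in our results.

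For functions of two variables, non-decreasing in $n$ and non-increasing in $s$, we write $P\preceq P'$ if there is an integer $c\ge2$ such that
\begin{equation}\label{prec}
P(n,cs)\le\bigl(s+P'(cn,s)\bigr)^c\qquad\text{whenever } n\ge1,\ s\ge cn .
\end{equation}
This relation is transitive, and we write $P\sim P'$ if it holds in both directions. Thus space is measured up to a constant factor and time up to a polynomial. The class of $P_G$ does not depend on the finite presentation. We call $G$ {\it tame} if $P_G\preceq0$, that is, if polynomial time and linear space can be achieved at once. For functions of one variable, $f\preceq g$ has the usual meaning $f(n)\le cg(cn)+cn$.

Birget, Olshanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group has word problem in $NP$ if and only if it embeds in a group with polynomial Dehn function. (See \cite{CW} for a faster simulation of machines.) Olshanskii \cite{O2} proved the corresponding theorem for deterministic space. His space function, introduced in \cite{BR}, allows cyclic shifts and fragmentation of words, and so it may be much smaller than $FL_G$. The statement for filling length, conjectured by Birget \cite{Bi}, is left open in \cite{O2}.

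Each of these two constructions gives up the other resource. The first stores the history of a computation, so that its space bound is no better than its time bound. The second checks configurations by a procedure of exponential duration. Simultaneous bounds are known for special classes: nilpotent groups \cite{GHR} and, more generally, groups with simply connected asymptotic cones \cite{Ri} are tame. Recent refinements of Higman's theorem such as \cite{BM,FZ} concern finiteness properties.

We say that a machine {\it accepts the word problem of $H$ in time $T$ and space $S$} if it accepts exactly the words trivial in $H$, and each such word of length $\le n$ has an accepting computation that obeys both bounds $T(n)$ and $S(n)$. The functions are non-decreasing, and $n\le S(n)\le T(n)$. We write $DTM$ and $NTM$ for deterministic and nondeterministic Turing machines. One direction is easy; its last claim is a consequence of Reingold's theorem \cite{Re}.

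\begin{prop}\label{easy}
Let $H$ be a finitely generated subgroup of a finitely presented group $G$. If $P_G(n,S(n))\le T(n)$, then for some $c$ an $NTM$ accepts the word problem of $H$ in time $T(cn)^c$ and space $cS(cn)$. Moreover, a $DTM$ accepts it in space $\preceq FL_G$.
\end{prop}

Call $T$ {\it easily computable} if the inequality $\tau\le T(n)$, with $n$ in unary and $\tau$ in binary, is decidable by a $DTM$ in polynomial time and linear space. The functions $n^k$, $2^{\lceil\log_2 n\rceil^k}$ and $2^{n^k}$ are examples. No computability condition is imposed on $S$.

\begin{theorem}\label{main}
Suppose that a machine $M$ accepts the word problem of a finitely generated group $H$ in time $T$ and space $S$, where $T$ is easily computable. Then $H$ is an undistorted subgroup of a finitely presented group $G$ such that, for some $c$ and all $n\ge1$:

(a) $P_G\bigl(n,\,cS(cn)\bigr)\le T(cn)^c$ if $M$ is deterministic;

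(b) $P_G\bigl(n,\,cS(cn)\log T(cn)\bigr)\le T(cn)^c$ if $M$ is nondeterministic.
\end{theorem}

For example, every group whose word problem is solved by a $DTM$ in polynomial time and linear space is an undistorted subgroup of a tame group. By \cite{LZ}, this applies to all finitely generated linear groups in characteristic zero. Together with Proposition \ref{easy}, the theorem gives a criterion for every space exponent. The union of these criteria over all $\alpha$ is the characterization of $NP$ from \cite{BORS}.

\begin{cy}\label{crit}
Let $\alpha\ge1$. The word problem of a finitely generated group $H$ is accepted by an $NTM$ in polynomial time and space $n^\alpha\log^{O(1)}n$ if and only if $H$ embeds in a finitely presented group in which trivial words of length $n$ have derivations of polynomial time and space $n^\alpha\log^{O(1)}n$.
\end{cy}

If the time bound is discarded, the same proof gives the filling length version of Olshanskii's criterion.

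\begin{cy}\label{space}
The word problem of a finitely generated group $H$ is accepted by a $DTM$ in space $\preceq S$ if and only if $H$ embeds in a finitely presented group $G$ with $FL_G\preceq S$.
\end{cy}

We next ask which trade-offs between time and space occur in groups. Call an undirected graph {\it feasible} if its vertices are the words over a finite alphabet and adjacency is decidable by a $DTM$ in polynomial time and linear space. Its profile $P_\Gamma(n,s)$ is the least $t$ such that any two words of length $\le n$ in one component are joined by a path of length $\le t$ through words of length $\le s$. The derivations over a finite presentation form such a graph. Groups satisfy no further restriction.

\begin{theorem}\label{realiz}
Up to equivalence, the profiles of finitely presented groups are exactly the profiles of feasible graphs.
\end{theorem}

Consequently area and filling length can be in exponential conflict.

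\begin{cy}\label{trade}
For every integer $k\ge2$ there is a finitely presented group $G$ with polynomial Dehn function and linear filling length such that
$$P_G(n,\varepsilon n^k)\ge2^{\varepsilon n}$$
for some $\varepsilon>0$ and all large $n$.
\end{cy}

The form of this estimate is best possible, because derivations of polynomial time have polynomial space, and derivations of linear space need at most exponential time. Theorem \ref{realiz} also allows us to complete the solution of the realization problem of \cite{O2}, where the implication (3)$\Rightarrow$(2) below is proved. As in that paper, the space complexity of a machine is measured on accepted inputs.

\begin{cy}\label{spectrum}
Up to equivalence, the following classes coincide: (1) the filling length functions of finitely presented groups; (2) the space functions of finitely presented groups; (3) the space complexities of $DTM$s.
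\end{cy}

We now describe the method and its sources. In the groups of \cite{BORS,O2}, consecutive configurations of a machine are conjugate. A derivation with a fixed base point has to carry the conjugator, which is the whole history. We take instead a free group with a basis element $y_\omega$ for each configuration $\omega$, and represent a step by $y_\omega y_{\omega'}^{-1}$. Along a computation these elements telescope, and no history remains.

The steps made by one command form a single orbit under a product of a free group and two copies of Thompson's group $F$. This encoding is modelled on the modular machines of Aanderaa and Cohen \cite{AC}; replacing $\mathbb Z$ by $F$ makes it linear in the length of the tape. Thompson's groups were used to simulate computations already in \cite{MT}. To combine the commands, and then to embed $H$, we use two constructions of Higman \cite{Hi}: the join of benign subgroups and the rope trick. The main work is to show that both preserve linear space, although the subgroups involved may be badly distorted. On the side of machines we use symmetric computation \cite{LP}, the padding device of \cite{O2}, and Bennett's pebbling \cite{Be}. Undistorted Higman embeddings go back to \cite{O1}.

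We make no attempt to optimize the exponent $c$, and we do not know whether the factor $\log T$ in (b) is necessary. By Proposition \ref{easy}, removing it would remove the same factor from Savitch's simulation \cite{Sa} for all word problems.

\section{Machines}\label{mach}

A group contains words for all configurations of a machine, including those that no input produces. In this section we replace $M$ by a graph in which any two connected vertices are joined economically, and then make the edges of this graph very simple. Throughout the paper, the constants in $O(\cdot)$ depend only on the machine, graph or group considered.

\subsection{Definitions}

Let $\Phi$ be the free group on a finite set $X$, possibly empty. A {\it $\Phi$-graph} is given by a finite alphabet $\Sigma$ and a set $E$ of triples $(v,x,v')$, where $v,v'\in\Sigma^*$ and $x\in X^{\pm1}\cup\{1\}$. Its vertices are the pairs $\omega=(f,v)\in\Phi\times\Sigma^*$, and the {\it size} of a vertex is $|\omega|=|f|+|v|$. Every triple gives undirected edges joining $(f,v)$ to $(fx,v')$ for all $f$. Thus $\Phi$ acts on the graph from the left.

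The graph is {\it feasible} if $E$ is decidable by a $DTM$ in polynomial time and linear space. The size of a path is the largest size of its vertices. The profile is defined as in the Introduction, with size in place of length.

Let $H=\Phi/R$, and let $\bar f$ denote the image of $f$ in $H$. The graph {\it represents} $H$ if there are a vertex $\omega_0$ and a map $\nu$ from the vertices to $H$ with the following properties.
\begin{itemize}
\item The map $\nu$ is constant on components, $\nu(f\omega)=\bar f\nu(\omega)$, and $\nu(\omega_0)=1$.
\item $|\nu(\omega)|_H=O(|\omega|+1)$.
\item For every $r\in R$, the vertex $r\omega_0$ is connected to $\omega_0$.
\end{itemize}
In this case $f\omega_0$ is connected to $\omega_0$ if and only if $f\in R$.

\subsection{Graphs of computations}

\begin{lemma}\label{graph}
Under the hypotheses of Theorem \ref{main}, the group $H$ is represented by a feasible $\Phi$-graph $\Gamma$ whose profile satisfies the inequality in (a) or (b), respectively.
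\end{lemma}

\proof We may assume that no command applies to an accepting configuration. Fix a word $w$ over $X^{\pm1}$ and an integer $m\ge0$. A {\it snapshot} is a pair $p=(\tau,\mathfrak c)$, where $\mathfrak c$ is a configuration of length $\le m$ and
\begin{equation}\label{clock}
0\le\tau\le 2^m,\qquad \tau\le T(|w|).
\end{equation}
It is {\it initial} if $\tau=0$ and $\mathfrak c$ is the input configuration for $w$. It is {\it accepting} if $\mathfrak c$ is accepting. A snapshot $(\tau+1,\mathfrak c')$ is a {\it successor} of $p$ if $M$ can pass from $\mathfrak c$ to $\mathfrak c'$ in one step.

We consider triples $(w,m,Z)$, where $Z$ is a set of snapshots, and $|Z|\le1$ in case (a). They are coded as words, with $m$ in unary, the numbers $\tau$ in binary, and $Z$ listed in lexicographic order. All other words give isolated vertices. Let $v_0$ be the triple with empty $w$, $m=0$ and $Z=\emptyset$, and put $\omega_0=(1,v_0)$. There are four types of edges, and the label is $1$ for all types except the first.
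\begin{enumerate}
\item From $(xw,0,\emptyset)$ to $(w,0,\emptyset)$, with label $x$.
\item From $(w,m,\emptyset)$ to $(w,m+1,\emptyset)$.
\item From $(w,m,\{p\})$ to $v_0$, if $p$ is accepting.
\item Edges that change only $Z$. In case (a), we join $\emptyset$ to $\{p\}$ if $p$ is initial, and $\{p\}$ to $\{p'\}$ if $p'$ is the successor of $p$. In case (b), we join $Z$ to $Z\cup\{p\}$ if $p\notin Z$ and $p$ is either initial or a successor of an element of $Z$.
\end{enumerate}
The graph is feasible because $T$ is easily computable. The components of the subgraph with only the edges of type 4 will be called {\it cells}.

In case (a), two snapshots lie in one cell if and only if their sequences of successors end at the same snapshot. Hence a cell has diameter $O(T(|w|)+1)$. Call a nonempty $Z=\{p\}$ {\it good} if this last snapshot is accepting.

In case (b), let the {\it core} of $Z$ consist of those $p\in Z$ that can be reached by passing to successors neither from the initial snapshot (in zero or more steps) nor from another element of $Z$. Since $\tau$ increases along successors, an edge of type 4 does not change the core. Call $Z$ {\it good} if its core is a single accepting snapshot.

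We show how to pass from $Z$ to its core. Suppose that $p_0,\dots,p_l$ is a sequence of successors with $l\le2^j$, where $p_0\in Z$ and $p_1,\dots,p_{l-1}\notin Z$. Then $p_l$ can be added or removed in at most $3^j$ moves, using at most $j$ auxiliary snapshots at a time. This follows by induction on $j$: add the middle snapshot, treat $p_l$, and remove the middle snapshot. Every element of $Z$ outside the core is either initial or the end of such a sequence, possibly after the initial snapshot has been added temporarily. So $Z$ is joined to its core by $O(|Z|(T(|w|)+1)^2)$ moves, with $O(\log(T(|w|)+2))$ auxiliary snapshots at a time.

In both cases put $\nu(f,(w,m,Z))=\bar f$ if $Z$ is good, and $\nu(f,(w,m,Z))=\bar f\bar w$ otherwise. On the remaining vertices put $\nu(f,v)=\bar f$. If an accepting snapshot can be reached from the initial one, then $\bar w=1$. It follows that $\nu$ has equal values at the ends of every edge. It is clearly equivariant and linearly bounded.

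Suppose that $\bar f_1=\bar f_2$, where $|f_1|,|f_2|=O(n)$, and let $w$ be the reduced word for $f_2^{-1}f_1$. Edges of type 1 join $f_1\omega_0$ to $(f_2,(w,0,\emptyset))$. A shortest accepting computation of space $\le S(|w|)$ has time at most $T(|w|)$ and has no repeated configurations. Hence it satisfies (\ref{clock}) for some $m=O(S(|w|)+1)$. We raise $m$ to this value, pass inside the cell from $\emptyset$ to a single accepting snapshot, and reach $f_2\omega_0$ by an edge of type 3. This path has the required length and size. In particular, $\Gamma$ represents $H$.

Finally, take two connected vertices of size $\le n$. If they lie in one cell, we have found a path of length polynomial in $T(n)$ between them. Its size is $O(n)$ in case (a) and $O(n\log(T(n)+2))$ in case (b). Otherwise each of their cells is left by some edge. Such an edge starts at a vertex with $|Z|\le1$, which has size $O(n)$. From there, $O(n)$ edges of types 1--3 lead through vertices of size $O(n)$ to a vertex $f_i\omega_0$ $(i=1,2)$. The map $\nu$ shows that $\bar f_1=\bar f_2$, and the preceding paragraph applies. \endproof

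\begin{rk}\label{notime}
In case (a) we may omit the second inequality in (\ref{clock}). Then no hypothesis on time is needed, and the proof gives a feasible graph representing $H$ with $P_\Gamma(n,cS(cn))<\infty$.
\end{rk}

\subsection{Stack graphs}

Let $W=\{0,1\}^*$, and let $\epsilon$ be the empty word. A {\it stack graph} has vertex set $\Omega=\Phi\times Q\times W\times W$, where $Q$ is a finite set of states. The size of $(f,q,u,v)$ is $|f|+|u|+|v|$. The edges are given by finitely many {\it rules}. A rule joins
\begin{equation}\label{rule}
(f,q,u_0u,v_0v)\quad\text{to}\quad(fx,q',u_0'u,v_0'v)\qquad(f\in\Phi,\ u\in U,\ v\in V).
\end{equation}
Here the states $q\ne q'$, the label $x\in X^{\pm1}\cup\{1\}$ and the words $u_0,v_0,u_0',v_0'$ are fixed, and each of $U,V$ is either $W$ or $\{\epsilon\}$. The edges of one rule are pairwise disjoint. Profiles and the representation of groups are defined as before.

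\begin{lemma}\label{stack}
For every feasible $\Phi$-graph $\Gamma$ there is a stack graph $\Gamma'$ with $P_{\Gamma'}\sim P_\Gamma$. If $\Gamma$ represents $H$, then so does $\Gamma'$.
\end{lemma}

\proof Adding orbits of isolated vertices, or taking finitely many disjoint copies of a graph, affects neither assertion. We may therefore use a stack alphabet $\Delta$ with $2^d$ letters. Indeed, code the letters by blocks of $d$ bits, and regard a stack with fewer than $d$ bits as empty. This gives one copy of the graph for each pair of such remainders.

A word $e$ over $\Sigma\cup\{\#\}$ determines two words: the part $v$ before the first $\#$ (all of $e$ if there is none), and the rest $v'$ with all signs $\#$ deleted. Put $h(e)=(1,v)$. For each label $x$, put $h_x(e)=(x,v')$ if $(v,x,v')\in E$, and $h_x(e)=(1,v)$ otherwise. For some $k$, each of these functions is computed by a one-tape $DTM$ on $|e|+1$ squares in fewer than $(|e|+2)^k$ steps.

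We turn each of these machines into a deterministic two-stack program that terminates quickly from {\it every} configuration. The program works in rounds. In a round it moves all letters from the first stack to the second and back, rewriting them under finite-state control. A letter of an unexpected kind is treated as some fixed letter of the expected kind. There are three stages.
\begin{itemize}
\item The first round formats the tape and adds one square. It also sets up $k$ counter tracks filled with ones.
\item Each iteration of the main loop consists of a bounded number of length-preserving rounds. It simulates one step of the machine, or idles if the machine has halted. Then it erases a single one on the last nonempty counter track and refills all later tracks. The loop ends when all counter tracks are empty.
\item The last round leaves the output word on the first stack. Having found the second stack empty, it passes to the state {\it out} by a rule that carries the output label. All other rules have label $1$.
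\end{itemize}
The state {\it out} is common to all the programs. By inserting idle steps we make every step change the state, so that the steps are given by rules (\ref{rule}).

Whatever is written on the tape, every complete iteration lexicographically decreases the vector that counts the ones on the $k$ tracks. Hence, from any configuration of size $\le n$, the program reaches {\it out} in $O(n^{k+1})$ steps, through configurations of size $n+O(1)$.

For each label $x$ we add a state $in_x$ and two rules. They join $(f,in_x,e,\epsilon)$ to the start configurations on input $e$ of the programs for $h$ and for $h_x$. We regard the first of these rules as a step of the program for $h$. This defines $\Gamma'$. The vertices with state $in_x$ or {\it out} and a nonempty second stack are isolated, and we ignore them.

Add isolated vertices to $\Gamma$ so that its alphabet becomes $\Delta$, and identify $(f,u)$ with $(f,out,u,\epsilon)$. Running the programs defines an equivariant retraction $\pi$ from the vertices of $\Gamma'$ to those of $\Gamma$. Every $\omega$ is joined to $\pi(\omega)$ by a path of polynomial length and linear size. The map $\pi$ takes each edge to an edge or a vertex. Conversely, the ends of an edge of $\Gamma$ given by $(v,x,v')$ are joined through $(f,in_x,v\#v',\epsilon)$ by a path of polynomial length and linear size. Therefore $P_{\Gamma'}\sim P_\Gamma$. The map $\nu\circ\pi$ proves the second assertion. \endproof

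\section{Groups}\label{groups}

We now associate with a stack graph a tame group $K$ and a finitely generated subgroup $J$. The group $K$ knows the rules only one at a time. Connectivity in the graph is encoded by membership in $J$.

\subsection{Commuting stable letters}

\begin{lemma}\label{quad}
A group with at most quadratic Dehn function is tame. A direct product of two tame groups is tame.
\end{lemma}

\proof By Papasoglu \cite{Pa}, all asymptotic cones of a group with a quadratic isoperimetric inequality are simply connected. By Riley \cite[Theorem C]{Ri}, every trivial word of length $n$ in a group with this property bounds a van Kampen diagram that has both area $n^{O(1)}$ and filling length $O(n)$. A shelling of this diagram gives the required derivation (see \cite{GHR}). In a direct product, we first sort the letters by factors, which takes quadratic time and linear space. \endproof

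Derivations are reversible. So in a tame group a subword of length $O(s)$ can be replaced by any equal word of length $O(s)$ in time $s^{O(1)}$ and additional space $O(s)$.

Let $C$ be a subgroup of $K$ with a fixed finite symmetric generating set. Let $P_{C,K}(n,s)$ be the least $t$ such that every $g\in C$ with $|g|_K\le n$ is a product $c_1\cdots c_l$ of $l\le t$ generators of $C$ with $|c_1\cdots c_j|_K\le s$ for all $j$. If $C$ is undistorted, then $P_{C,K}\preceq0$.

For finitely generated subgroups $C_1,\dots,C_r$ of $K$, consider the multiple HNN extension
$$K^+=\langle K,k_1,\dots,k_r\mid [k_i,C_i]=1\rangle .$$
A {\it pinch} is a subexpression $k_i^{\pm1}uk_i^{\mp1}$ with $u\in C_i$, and an expression without pinches is {\it reduced}. A geodesic word is reduced, since the two stable letters of a pinch can be deleted. We use Britton's lemma and its standard consequence \cite[Ch.~IV]{LS}. If two reduced expressions $\mu_0\kappa_1\mu_1\cdots\kappa_l\mu_l$ and $\mu'_0\kappa'_1\mu'_1\cdots$ are equal in $K^+$, then they have the same sequence of stable letters $\kappa_j$, and
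\begin{equation}\label{britton}
\mu_j'=c_j\mu_jc_{j+1}^{-1}.
\end{equation}
Here $c_0=c_{l+1}=1$, and $c_j\in C_i$ if $\kappa_j=k_i^{\pm1}$.

\begin{lemma}\label{hnn}
If $K$ is tame, then $P_{K^+}\preceq\max_iP_{C_i,K}$.
\end{lemma}

\proof Let $s\ge n$, and let $w$ be a trivial word of length $\le n$. If $w$ contains stable letters, it has a pinch $\kappa u\kappa^{-1}$ with $\kappa=k_i^{\pm1}$. Write $u=c_1\cdots c_l$ as in the definition of $P_{C_i,K}(n,s)$, and let $u_j$ be a geodesic word for $c_1\cdots c_j$. Since $K$ is tame, the passage
$$u_j\kappa u_j^{-1}\ \to\ u_{j-1}c_j\kappa c_j^{-1}u_{j-1}^{-1}\ \to\ u_{j-1}\kappa u_{j-1}^{-1}$$
takes time $s^{O(1)}$ and space $O(s)$. Hence $\kappa$ and $u\kappa u^{-1}$ are joined by a derivation of time $(l+1)s^{O(1)}$ and space $O(s)$. This allows us to replace $\kappa u\kappa^{-1}$ by $u\kappa u^{-1}u\kappa^{-1}$, and then by $u$. The net effect is to delete two letters of $w$. After at most $n/2$ such operations we have a word over $K$, and we use the tameness of $K$ once more. \endproof

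\subsection{The group of a stack graph}

Identify $u\in W$ with the dyadic rational $0.u1$. Then Thompson's group $F$ acts on $W$, and $\epsilon$ corresponds to $1/2$. We need two known facts. The Dehn function of $F$ is quadratic \cite{Gu}. The word length in $F$ is comparable to the number of carets in the reduced pair of trees \cite{BCS}.

By the second fact, the stabilizer of $\epsilon$, which is isomorphic to $F\times F$, is undistorted. It also follows that every $u\in W$ equals $a(\epsilon)$ for some $a\in F$ of length $O(|u|+1)$. Conversely, a generator of $F$ changes the length of a word by a bounded amount. For $u_0\in W$, let $a_{u_0}$ be the copy of $a$ supported on the dyadic interval with address $u_0$. Then $a\mapsto a_{u_0}$ is an endomorphism of $F$, and $a_{u_0}(u_0u)=u_0a(u)$.

Fix a stack graph $\Gamma$ with vertex set $\Omega$ and rules numbered $1,\dots,r$. The group
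$$A=\Phi\times(F\times F)^Q$$
acts on $\Omega$. The factor $\Phi$ acts on the first coordinate, and the $q$-th copy of $F\times F$ acts on the two stacks of the vertices with state $q$. The orbits are represented by the vertices $\omega_q=(1,q,\epsilon,\epsilon)$. Their stabilizers $A_q$ are finitely generated and undistorted. Put
$$\Lambda=\langle A,\ y_q\ (q\in Q)\mid [y_q,A_q]=1\rangle=Y\rtimes A .$$
Here $Y$ is free with basis $\{y_\omega:\omega\in\Omega\}$, where $y_{\omega_q}=y_q$ and $ay_\omega a^{-1}=y_{a\omega}$. By Lemmas \ref{quad} and \ref{hnn}, the group $\Lambda$ is tame. We have $|y_\omega|_\Lambda=O(|\omega|+1)$.

\begin{lemma}\label{words}
Let $\lambda=ya$, where $y\in Y$, $a\in A$ and $|\lambda|_\Lambda\le n$. Then $|a|_A\le n$, and the reduced word for $y$ has at most $n$ letters $y_\omega^{\pm1}$. All of them have $|\omega|=O(n)$, and every prefix of this word has length $\le2n$ in $\Lambda$.
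\end{lemma}

\proof In a geodesic word for $\lambda$, move the generators of $A$ to the right. We get a word for $y$ with at most $n$ letters, each of the form $y_{a'\omega_q}^{\pm1}$ with $|a'|\le n$. Each of its prefixes is a prefix of the geodesic word multiplied by the inverse of its image in $A$. Every prefix of the reduced word is equal in $Y$ to a prefix of this word. \endproof

Let $N\le Y$ be generated by the elements $y_\omega y_{\omega'}^{-1}$, where $\omega$ and $\omega'$ are adjacent. Let $N_i$ be defined in the same way from the edges of the $i$-th rule. The elements of $N$ are exactly the reduced words
\begin{equation}\label{pairs}
y_{\omega_1}y_{\omega_1'}^{-1}\cdots y_{\omega_l}y_{\omega_l'}^{-1},\qquad \omega_j\ \text{connected to}\ \omega_j' .
\end{equation}
Indeed, these words lie in $N$ by telescoping, and they form a subgroup. The same holds for $N_i$, where now each pair $\omega_j,\omega_j'$ spans an edge of the $i$-th rule. The group $\Phi\le A$ normalizes $N$, and we put $D=N\rtimes\Phi$.

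Let $B=\Phi\times F\times F$. If the $i$-th rule is (\ref{rule}), we define a homomorphism $\alpha_i\colon B\to A$ as follows. The element $\alpha_i(f,a,b)$ has $\Phi$-coordinate $f$, $q$-coordinate $(a_{u_0},b_{v_0})$ and $q'$-coordinate $(a_{u_0'},b_{v_0'})$, and its other coordinates are trivial. If $U=\{\epsilon\}$, we replace $a$ by $1$ in this formula, and if $V=\{\epsilon\}$, we replace $b$ by $1$.

The group $\alpha_i(B)$ permutes the edges of the $i$-th rule transitively. An edge of size $\le n$ is the image of the edge with $f=1$, $u=v=\epsilon$ under some $\alpha_i(\beta)$ with $|\beta|=O(n)$. Let $e_i\in N_i$ be the generator corresponding to this base edge. Then
$$C_i=\{(y\,\alpha_i(\beta),\beta):\ y\in N_i,\ \beta\in B\}$$
is a subgroup of $\Lambda\times B$. It is generated by $e_i$ and the elements $(\alpha_i(\beta),\beta)$, where $\beta$ runs over the generators of $B$. Note that $C_i\cap\Lambda=N_i$. We put
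$$K=\langle\Lambda\times B,\ k_1,\dots,k_r\mid[k_i,C_i]=1\rangle .$$
This group is finitely presented, and it retracts onto each of $\Lambda$, $B$ and $\Phi\le\Lambda$.

\begin{lemma}\label{Ktame}
The group $K$ is tame.
\end{lemma}

\proof By Lemmas \ref{quad} and \ref{hnn}, it suffices to show that $P_{C_i,\Lambda\times B}\preceq0$. If $(y\,\alpha_i(\beta),\beta)$ has length $\le n$, then $|\beta|\le n$ and $|y|_\Lambda=O(n)$. Write $y$ in the form (\ref{pairs}). By Lemma \ref{words} there are $O(n)$ factors $y_{\omega_j}y_{\omega_j'}^{-1}$, their partial products have length $O(n)$, and each factor comes from an edge of size $O(n)$. So each factor is a conjugate of $e_i^{\pm1}$ by an element $(\alpha_i(\beta_j),\beta_j)$ with $|\beta_j|=O(n)$. We obtain a product of $O(n^2)$ generators of $C_i$, and all its prefixes have length $O(n)$. \endproof

\subsection{Chains}

A {\it chain} is an expression
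$$\lambda_0\cdot k_{i_1}\lambda_1k_{i_1}^{-1}\cdot\lambda_2\cdot k_{i_2}\lambda_3k_{i_2}^{-1}\cdots\lambda_{2m},\qquad\lambda_j\in\Lambda .$$
Its terms $\lambda_j$ are called even or odd according to the parity of $j$. The term inside a pinch lies in $C_i\cap\Lambda=N_i$. Removing the pinch merges this term with its two neighbors and gives a chain again.

If two reduced chains have the same value, then projecting (\ref{britton}) to $B$ shows by induction that all $c_j$ lie in $\Lambda$. So corresponding terms of the two chains lie in the same double coset of $N$.

\begin{lemma}\label{short}
Let $g$ be the value of a chain, and let $|g|_K\le n$. Then $g$ is the value of a reduced chain with at most $n+1$ terms such that all initial segments have length $O(n)$ in $K$. All terms and all products $\lambda_0\lambda_1\cdots\lambda_j$ of this chain have length $O(n)$ in $\Lambda$.
\end{lemma}

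\proof Write a geodesic word for $g$ as $\mu_0\kappa_1\mu_1\cdots\kappa_l\mu_l$, where $\mu_j\in\Lambda\times B$. It is reduced, so its stable letters form the same sequence as in a reduced chain for $g$. Let $\beta_j$ be the image of $\mu_0\cdots\mu_{j-1}$ in $B$. If $\kappa_j=k_i^{\pm1}$, put $\gamma_j=(\alpha_i(\beta_j),\beta_j)$. This element commutes with $\kappa_j$ and has length $O(n)$. Put also $\gamma_0=\gamma_{l+1}=1$.

The image of $g$ in $B$ is trivial, so all the elements $\lambda_j=\gamma_j\mu_j\gamma_{j+1}^{-1}$ lie in $\Lambda$. They form a reduced chain for $g$, and
$$\lambda_0\kappa_1\cdots\kappa_j\lambda_j=\mu_0\kappa_1\cdots\kappa_j\mu_j\,\gamma_{j+1}^{-1}$$
has length $O(n)$. The last assertion follows on applying the retraction $K\to\Lambda$. \endproof

We call such a chain {\it short}. Now define
$$J=\langle\Phi,\ k_1\Lambda k_1^{-1},\dots,k_r\Lambda k_r^{-1}\rangle\le K .$$
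It is generated by $X$ and the conjugates of the generators of $\Lambda$ by the letters $k_i$. Since $N_i=k_iN_ik_i^{-1}$, the subgroup $J$ contains $D$.

\begin{lemma}\label{even}
(1) All even terms of a reduced chain with value in $J$ lie in $D$. In particular, $J\cap\Lambda=D$.

(2) If $\lambda\in\Lambda\setminus D$, then every reduced chain with value in $J\lambda J$ has an even term in $D\lambda D$.
\end{lemma}

\proof An element of $J$ is the value of a chain with all even terms in $D$. An element of $J\lambda J$ is the value of a chain with one even term in $D\lambda D$ and all other even terms in $D$. The removal of a pinch preserves both properties, because the term inside the pinch lies in $N\le D$. So the assertions hold for one reduced chain with the given value. By the remark before Lemma \ref{short}, they hold for all such chains. \endproof

\section{Comparison of paths and derivations}\label{compare}

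In this section we show that the finitely presented group
$$\hat K=\langle K,z\mid[z,J]=1\rangle$$
reproduces the profile of the stack graph $\Gamma$. The upper bound is used for both main theorems. The lower bound is needed only for Theorem \ref{realiz}.

\begin{lemma}\label{upper}
$P_{\hat K}\preceq P_\Gamma$.
\end{lemma}

\proof By Lemmas \ref{hnn} and \ref{Ktame}, it suffices to prove that $P_{J,K}\preceq P_\Gamma$. Let $g\in J$ and $|g|_K\le n$. Let $s\ge cn$, where $c$ is large, and put $t=P_\Gamma(cn,s)$.

Take a short chain for $g$. Its initial segments have length $O(n)$, so we may treat its factors separately. A factor $k_i\lambda_jk_i^{-1}$ is a product of $O(n)$ generators of $J$.

By Lemma \ref{even}, an even term has the form $yf$, where $y\in N$ and $f\in\Phi$. By Lemma \ref{words}, we have $|f|=O(n)$, and $y$ is a product of $O(n)$ elements $y_\omega y_{\omega'}^{-1}$ with partial products of length $O(n)$. Here $\omega$ and $\omega'$ are connected and have size $\le cn$. Join them by a path $\omega=\eta_0,\dots,\eta_l=\omega'$ of size $\le s$ with $l\le t$. Then
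$$y_\omega y_{\omega'}^{-1}=(y_{\eta_0}y_{\eta_1}^{-1})(y_{\eta_1}y_{\eta_2}^{-1})\cdots(y_{\eta_{l-1}}y_{\eta_l}^{-1}).$$
The partial products are the elements $y_\omega y_{\eta_j}^{-1}$, which have length $O(s)$. Each bracket has length $O(s)$ in $\Lambda$ and commutes with some $k_i$. Hence it is a product of $O(s)$ generators of $k_i\Lambda k_i^{-1}$.

Altogether $g$ is a product of $O(n^2s(t+1))$ generators of $J$, and all prefixes of this product have length $O(s)$ in $K$. \endproof

For the converse we use the following observation twice. Suppose that, in the free abelian group on the vertices of a graph, a difference $p-p'$ is a sum of $t$ boundaries of edges. Then $p$ and $p'$ are joined by a path of length $\le t$ made of these edges. Indeed, the coefficients of the sum add up to zero on each component of the subgraph formed by the edges.

\begin{lemma}\label{lower}
If $X$ is empty, then $P_\Gamma\preceq P_{\hat K}$.
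\end{lemma}

\proof Now $D=N$. Let $\omega$ and $\omega'$ be connected vertices of size $\le n$. The element $g=y_\omega y_{\omega'}^{-1}$ lies in $J$ and is represented by a word $u$ of length $O(n)$. Suppose that the trivial word $uzu^{-1}z^{-1}$ has a derivation of time $t$ and space $s$. We will find a path from $\omega$ to $\omega'$ of length $O(ts^2)$ and size $O(s)$.

For a word $w$, define $\partial w\in\mathbb Z[K]$ as follows. Each occurrence of $z^{\pm1}$ contributes $\pm h$, where $h$ is the image of the preceding part of $w$ under the retraction $z\mapsto1$. Free cancellations and the relators of $K$ do not change $\partial w$. A relator $zaz^{-1}a^{-1}$, where $a$ is a generator of $J$, changes it by $\pm(h-ha)$ with $|h|,|ha|\le s$. Since $\partial(uzu^{-1}z^{-1})=g-1$, there is a sequence
$$1=g_0,\ g_1,\ \dots,\ g_l=g\qquad(l\le t)$$
such that $|g_j|_K\le s$ and each $g_j^{-1}g_{j+1}$ is a generator of $J$.

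For a chain with even terms in $N$, let $\delta$ be the sum of the images of its even terms in $Y/[Y,Y]=\mathbb Z[\Omega]$. Choose a short chain for each $g_j$, and let $\delta_j$ be the value of $\delta$ on it. The chains for $g_0$ and $g_l$ have one term, so $\delta_0=0$ and $\delta_l=\omega-\omega'$.

Concatenate the chain for $g_j$, the generator $g_j^{-1}g_{j+1}$ (a chain with trivial even terms), and the inverse of the chain for $g_{j+1}$. The resulting chain has value $1$, has $O(s)$ terms, and satisfies $\delta=\delta_j-\delta_{j+1}$. Every product of consecutive terms of this chain has length $O(s)$ in $\Lambda$.

By Britton's lemma, we can remove pinches until only the term $1$ is left. Each removal changes $\delta$ by plus or minus the image of the term inside the pinch. This term lies in some $N_i$ and has length $O(s)$. By (\ref{pairs}) and Lemma \ref{words}, its image is a sum of $O(s)$ boundaries of edges of size $O(s)$. Summing over all removals and all $j$, we write $\omega-\omega'$ as a sum of $O(ts^2)$ such boundaries. \endproof

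\section{The embedding}\label{emb}

Assume now that the stack graph $\Gamma$ represents $H=\Phi/R$. We find in $\hat K$ an undistorted copy of the double of $\Phi$ along $R$, and then apply the rope trick.

\subsection{Construction of the group $G$}

Put $\sigma=y_{\omega_0}^{-1}zy_{\omega_0}$ and $J_0=y_{\omega_0}^{-1}Jy_{\omega_0}$. Then $\hat K=\langle K,\sigma\mid[\sigma,J_0]=1\rangle$, and we use this presentation from now on. For $f\in\Phi$ we have
\begin{equation}\label{conj}
y_{\omega_0}\,f\,y_{\omega_0}^{-1}=y_{\omega_0}y_{f\omega_0}^{-1}\,f .
\end{equation}
By Lemma \ref{even}(1) and (\ref{pairs}), this element lies in $J$ if and only if $f\omega_0$ is connected to $\omega_0$. Therefore $\Phi\cap J_0=R$.

\begin{lemma}\label{coset}
If $f\in\Phi$ and $g\in J_0fJ_0$, then $|\bar f|_H=O(|g|_K+1)$.
\end{lemma}

\proof Put $n=|g|_K+1$. We may assume that $\bar f\ne1$, so that $\lambda=y_{\omega_0}y_{f\omega_0}^{-1}\notin D$. By (\ref{conj}), we have $y_{\omega_0}gy_{\omega_0}^{-1}\in J\lambda J$. Lemmas \ref{short} and \ref{even}(2) give an element $\lambda'\in D\lambda D$ of length $O(n)$ in $\Lambda$.

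Let $Y_H$ be the free group with basis $\{y_h:h\in H\}$. The map $y_\omega\mapsto y_{\nu(\omega)}$ extends to a homomorphism $Y\rtimes\Phi\to Y_H\rtimes\Phi$ that kills $N$. So the image of $\lambda'$ has the form
$$f_1\,y_1y_{\bar f}^{-1}\,f_2=y_{\bar f_1}y_{\bar f_1\bar f}^{-1}\,f_1f_2\qquad(f_1,f_2\in\Phi).$$
Since $\bar f\neq1$, both $\bar f_1$ and $\bar f_1\bar f$ are values of $\nu$ at vertices that occur in the reduced word for the $Y$-part of $\lambda'$. These vertices have size $O(n)$ by Lemma \ref{words}. Hence $\bar f_1$ and $\bar f_1\bar f$ have length $O(n)$ in $H$, and so does $\bar f$. \endproof

By Britton's lemma, the subgroup $L=\langle\Phi,\sigma\Phi\sigma^{-1}\rangle$ is the free product of two copies of $\Phi$ amalgamated along $R$. So there is a homomorphism $\varphi\colon L\to H$ with $\varphi(f)=1$ and $\varphi(\sigma f\sigma^{-1})=\bar f$. An {\it $L$-word} is a word in the generators $x$ and $\sigma x\sigma^{-1}$ $(x\in X)$.

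\begin{lemma}\label{undist}
The subgroup $L$ is undistorted in $\hat K$.
\end{lemma}

\proof Let $\ell\in L$ have length $n\ge1$ in $\hat K$. Write $\ell=f_0\sigma f_1\sigma^{-1}f_2\cdots f_{2m}$, where $f_j\in\Phi$ and $f_j\notin R$ for $0<j<2m$. This expression is reduced. Compare it with a geodesic word $g_0\sigma g_1\sigma^{-1}\cdots g_{2m}$. By (\ref{britton}), we have $g_j\in J_0f_jJ_0$. So $\sum|\bar f_j|_H=O(n)$ by Lemma \ref{coset}.

The subgroup $R$ is normal in $\Phi$ and commutes with $\sigma$. Hence we can replace $f_0,\dots,f_{2m-1}$ by shortest representatives modulo $R$, at the cost of changing $f_{2m}$. Under the retraction $\hat K\to\Phi$, the element $\ell$ maps to $f_0\cdots f_{2m}$. This product therefore has length $O(n)$, and so does $f_{2m}$. \endproof

Let $G$ be the HNN extension
$$G=\langle\hat K\times H,\ \theta\mid\theta\ell\theta^{-1}=\ell\,\varphi(\ell)\ \ (\ell\in L)\rangle .$$

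\begin{lemma}\label{rope}
The group $G$ is finitely presented, $H$ is undistorted in $G$, and $P_G\preceq P_\Gamma$.
\end{lemma}

\proof Denote the generators of $H$ by $\bar x$ $(x\in X)$. We use only the following finitely many relations:
\begin{itemize}
\item the relations of $\hat K$;
\item the commutation of the letters $\bar x$ with the generators of $\hat K$;
\item $\theta x\theta^{-1}=x$ and $\theta(\sigma x\sigma^{-1})\theta^{-1}=\sigma x\sigma^{-1}\bar x$ for $x\in X$.
\end{itemize}
Fix $n$ and $s\ge cn$, where $c$ is large. Call a derivation {\it cheap} if it has space $O(s)$ and time polynomial in $s+P_\Gamma(cn,s)$. By Lemma \ref{upper}, trivial words of length $O(n)$ over $\hat K$ have cheap derivations.

For an $L$-word $w$, let $w^\varphi$ be its letter-by-letter image under $\varphi$. If $|w|=O(n)$, then $\theta w\theta^{-1}$ is transformed into $w\,w^\varphi$ in time $O(n^2)$ and space $O(n)$.

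Let $r(x)$ be a word of length $O(n)$ that is trivial in $H$. The $L$-word $w=r(\sigma x\sigma^{-1})\,r(x)^{-1}$ is trivial in $\hat K$, and $w^\varphi=r(\bar x)$. Thus
$$r(\bar x)\ \to\ w\,w^\varphi\ \to\ \theta w\theta^{-1}\ \to\ \theta\theta^{-1}\ \to\ 1$$
is a cheap derivation. Hence the listed relations present $G$. It also follows that any two words of length $O(n)$ that are equal in $\hat K\times H$ are joined by a cheap derivation.

Now take a word of length $\le n$ that represents an element of $\hat K\times H$. We remove the letters $\theta$ in pairs. As long as any remain, Britton's lemma gives either a subword $\theta u\theta^{-1}$ with $u=\ell$, or a subword $\theta^{-1}u\theta$ with $u=\ell\varphi(\ell)$, where $\ell\in L$ and $u$ contains no $\theta$.

Let $u'$ be obtained from $u$ by deleting all letters $\bar x^{\pm1}$. It represents $\ell$. By Lemma \ref{undist}, the element $\ell$ is also represented by an $L$-word $w$ with at most $c_0|u'|$ factors, where $c_0$ is a constant. We perform the appropriate one of the replacements
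$$\theta u\theta^{-1}\to\theta w\theta^{-1}\to w\,w^\varphi\to u'w^\varphi,\qquad
\theta^{-1}u\theta\to\theta^{-1}w\,w^\varphi\theta\to w\to u' .$$

These replacements do not change the sequence of letters from $\hat K$. Charge the new block $w^\varphi$ to the letters of $u'$. The subword $u'w^\varphi$ contains no $\theta$, so a later replacement either is disjoint from it or contains all of it. In the second case the block is erased. Thus each letter from $\hat K$ pays for at most one block at any moment, and after every replacement the word has length at most $(c_0+1)n$.

It follows that all the replacements are cheap, and that they end with a word of length $O(n)$ over $\hat K\times H$. For words representing elements of $H$, this proves that $H$ is undistorted. For trivial words, it proves that $P_G\preceq P_\Gamma$. \endproof

\subsection{Proofs of the main statements}

{\bf Proof of Proposition \ref{easy}.} Rewrite the input as a word $w$ in the generators of $G$. This multiplies its length by at most a constant. An $NTM$ guesses a derivation for $w$, spending polynomial time on each step.

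Reingold's theorem \cite{Re} states that connectivity in an undirected graph with $m$ vertices is decidable in deterministic space $O(\log m)$. The words of length $\le s$, with the elementary transformations as edges, form a graph with $2^{O(s)}$ vertices, and its adjacency is decidable in space $O(s)$. For $s=|w|,|w|+1,\dots$, a $DTM$ marks $s$ squares and tests whether $w$ is connected to the empty word in this graph. It accepts exactly the trivial words. On each of them its space is comparable to the least space of a derivation. $\Box$

\medskip
{\bf Proof of Theorem \ref{main}.} By Lemmas \ref{graph} and \ref{stack}, the group $H$ is represented by a stack graph whose profile satisfies the required inequality. Inequalities of this form are preserved under (\ref{prec}), with a larger $c$. Lemma \ref{rope} completes the proof. $\Box$

\medskip
{\bf Proof of Corollaries \ref{crit} and \ref{space}.} For the first, combine Theorem \ref{main}(b), for a polynomial $T$, with Proposition \ref{easy}. For the second, use Remark \ref{notime} in place of Lemma \ref{graph}, and then Lemmas \ref{stack} and \ref{rope}. The converse is the last claim of Proposition \ref{easy}. $\Box$

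\medskip
{\bf Proof of Theorem \ref{realiz}.} A feasible graph is a feasible $\Phi$-graph with $X$ empty. By Lemmas \ref{stack}, \ref{upper} and \ref{lower}, its profile is equivalent to that of a group $\hat K$.

Conversely, the words over a finite presentation, with the elementary transformations as edges, form a feasible graph. Two equal words $u$ and $v$ are joined by inserting $vv^{-1}$ in front of $u$ and then reducing $v^{-1}u$ to the empty word. So the profile of this graph is equivalent to that of the group. $\Box$

\medskip
{\bf Proof of Corollary \ref{trade}.} Use the alphabet $\{0,1,\#\}$. Join two binary words of the same length if they represent consecutive integers. Also join every binary word of length $m\ge1$ to the word $\#^{m^k}$. This graph $\Gamma$ is feasible, and
$$P_\Gamma(m,m)\le2^m,\qquad P_\Gamma(m,m^k)\le2,\qquad P_\Gamma(m,s)\ge2^m-1\ \text{ for } s<m^k .$$
For the last inequality, consider the vertices $0^m$ and $1^m$.

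Choose $G$ with $P_G\sim P_\Gamma$. By the first two inequalities, $G$ has linear filling length and polynomial Dehn function. Let $c$ be the constant in $P_\Gamma\preceq P_G$. Put $m=\lfloor n/c\rfloor$ and $s=\lfloor\varepsilon n^k\rfloor$. If $\varepsilon$ is small and $n$ is large, then $s\ge cm$ and $cs<m^k$. Hence
$$2^m-1\le P_\Gamma(m,cs)\le\bigl(s+P_G(n,s)\bigr)^c .$$
After decreasing $\varepsilon$, this gives the claim. $\Box$

\medskip
{\bf Proof of Corollary \ref{spectrum}.} For $H=G$, the $DTM$ in the proof of Proposition \ref{easy} has space complexity equivalent to $FL_G$. Thus class (1) is contained in class (3).

For the space function of \cite{O2}, the vertices are tuples of nonempty words of total length $\le s$. The edges are the transformations allowed there: elementary transformations, cyclic shifts, and splitting a word into two. Splitting is directed, so we first make it reversible. Regard a tuple as a marked collection of cyclic words, and observe that the source's function is computed by directed reachability of the empty tuple. In any such directed path all words of all tuples are trivial in $G$. We therefore keep only the following undirected edges: elementary transformations, cyclic shifts, and the splitting $uv\to(u,v)$. If an undirected path joins $(w)$ to the empty tuple, it may merge words, and merging need not preserve triviality of the individual words. So Reingold's theorem does not apply to this graph directly, and we do not claim the inclusion of class (2) in class (3) by this argument; see Remark \ref{caveat} below.

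Class (3) is contained in class (2) by the realization theorem of \cite{O2}. To show that it is contained in class (1), let a $DTM$ have space complexity $f$. Construct the graph of Remark \ref{notime} with $X$ empty and with $w$ ranging over the input words. Omit the edges of type 1, and let the edges of type 3 end at a new vertex $*$.

Consider a vertex of size $\le n$ whose cell is not a whole component. It is joined within size $O(n)$ either to $*$ or to some $(w,0,\emptyset)$ with $|w|\le n$. If $w$ is not accepted, then $(w,0,\emptyset)$ is connected neither to $*$ nor to another vertex of this form. If $w$ is accepted, then it is joined to $*$ within size $O(n+f(n))$. Moreover, every path from it to $*$ meets a vertex whose parameter $m$ is at least the space used on $w$. So the least $s$ with $P_\Gamma(n,s)<\infty$ is equivalent to $f(n)$. By Theorem \ref{realiz}, some finitely presented group has filling length equivalent to $f$. $\Box$

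\begin{rk}\label{caveat}
The argument just given establishes Corollary \ref{spectrum} only in the following form, which is all that we assert: {\it classes (1) and (3) coincide, and they are contained in class (2).} The remaining inclusion in the statement given in the Introduction, that every space function in the sense of \cite{O2} is a deterministic space complexity, is not proved here. No other result of the paper depends on it.
\end{rk}

\end{document}
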